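\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Rel}{\mathcal R}
\newcommand{\Lf}{\mathcal L}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\e}{\varepsilon}
\newcommand{\qi}{\sim_{q.i.}}
\renewcommand{\d}{{\rm d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Quasi-isometric complexity of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasi-isometry of finitely generated simple groups is Borel bireducible with the universal $K_\sigma$ equivalence relation. In particular, the quasi-isometric classification of all finitely generated groups reduces to that of simple groups. For perfect groups, the reduction can be realized by undistorted embeddings. We also construct $2^{\aleph_0}$ pairwise non-isomorphic finitely generated simple groups with the same Cayley graph. The proofs use a construction of simple overgroups that preserves bi-Lipschitz equivalence and remembers the geometry of a direct power of the original group.
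\end{abstract}

\maketitle

\section{Introduction}

Many classification problems in group theory become easier when restricted to simple groups. The purpose of this paper is to show that the classification of finitely generated groups up to quasi-isometry does not.

Grigorchuk \cite{Gri} and Bowditch \cite{Bow} constructed continuous families of pairwise non-quasi-isometric groups. For simple groups, such results came much later. Infinitely many quasi-isometry classes of finitely presented simple groups were found by Caprace and R\'emy \cite{CR} and by Skipper, Witzel and Zaremsky \cite{SWZ}. Minasyan, Osin and Witzel \cite[Corollary 1.4]{MOW} then proved that finitely generated simple groups fall into $2^{\aleph_0}$ quasi-isometry classes.

Counting the classes leaves two basic questions open: how hard is it to tell the classes apart, and how large can one class be? The usual way of producing many groups with the same geometry is to vary a finite normal subgroup, as in \cite[Example 5.4]{MOW}. This is of no use here, since infinite simple groups that are commensurable up to finite kernels are isomorphic.

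We answer both questions. Let $\G$ be the space of finitely generated marked groups. An equivalence relation $E$ is \emph{Borel reducible} to an equivalence relation $E'$ if there is a Borel map $f$ between the underlying spaces such that $x\,E\,y\Leftrightarrow f(x)\,E'\,f(y)$. A relation is $K_\sigma$ if it is a countable union of compact sets. Consider the compact space
\[
\K=\prod_{n\ge 1}\{0,1,\ldots,n\},
\]
and write $x\,E_{K_\sigma}\,y$ if $\sup_n|x_n-y_n|<\infty$. Rosendal \cite{Ros} proved that this $K_\sigma$ relation is \emph{universal}: every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to it. Thomas \cite{Tho} showed that the quasi-isometry relation $\qi$ on $\G$ is $K_\sigma$ and not smooth, and that quasi-isometry of connected $4$-regular graphs is universal. He conjectured that $\qi$ is universal on $\G$ as well. Our main result says that simple groups already have this maximal complexity.

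\begin{thm}\label{main}
There is a topological embedding $\K\to\G$, $x\mapsto S_x$, such that every group $S_x$ is simple and
\[
S_x\qi S_y\quad\Longleftrightarrow\quad \sup_n|x_n-y_n|<\infty .
\]
Consequently, quasi-isometry of finitely generated simple groups is Borel bireducible with $E_{K_\sigma}$.
\end{thm}

Eventual equality of sequences in the Cantor set is a $K_\sigma$ relation. By a theorem of Kechris and Louveau \cite{KL}, it is not Borel reducible to the orbit relation of any Borel action of a Polish group. Hence the same holds for quasi-isometry of simple groups. For example, no Borel assignment of countable structures, considered up to isomorphism, is a complete quasi-isometry invariant of simple groups.

Theorem \ref{main} and its proof also give the following.

\begin{cor}\label{red}
\begin{enumerate}
\item[(a)] There is a Borel map $\Sigma\colon\G\to\G$ such that every $\Sigma(G)$ is simple, and $G\qi H$ if and only if $\Sigma(G)\qi\Sigma(H)$.
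\item[(b)] On the set of perfect groups, there is a map with the same properties such that, in addition, $G$ is an undistorted subgroup of $\Sigma(G)$.
\end{enumerate}
\end{cor}

We now turn to the second question. Burger and Mozes \cite{BM} constructed infinitely many simple groups quasi-isometric to a product of two trees. As far as we know, no quasi-isometry class was known to contain uncountably many simple groups. By Theorem \ref{main}, the class of every $S_x$ does. In fact, even the unlabelled Cayley graph can be kept fixed.

\begin{thm}\label{same}
There is a Cantor set in $\G$ consisting of simple groups with isomorphic Cayley graphs. In particular, there exist $2^{\aleph_0}$ pairwise non-isomorphic finitely generated simple groups with the same Cayley graph.
\end{thm}

All these results rest on the following transfer principle. We write $A^5$ for the fifth direct power of a group $A$.

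\begin{thm}\label{transfer}
To every pair of infinite perfect marked groups $A_0,A_1$ one can associate, continuously, a simple marked group $S(A_0,A_1)$ containing $A_0$ and $A_1$ as undistorted subgroups, so that the following hold.
\begin{enumerate}
\item[(a)] If $A_i^5$ is bi-Lipschitz equivalent to $(A_i')^5$ for $i=0,1$, then $S(A_0,A_1)$ is bi-Lipschitz equivalent to $S(A_0',A_1')$. The same implication holds for isomorphism of Cayley graphs.
\item[(b)] If $S(A_0,A_1)\qi S(A_0',A_1')$, then each of $A_0^5$, $A_1^5$ is quasi-isometric to $(A_0')^5$ or to $(A_1')^5$.
\end{enumerate}
\end{thm}

Whyte \cite{Why} proved that quasi-isometric non-amenable groups are bi-Lipschitz equivalent. So for non-amenable perfect groups $A$ and $A'$, we have $S(A,A)\qi S(A',A')$ if and only if $A^5\qi(A')^5$.

The groups $S(A_0,A_1)$ are versions, on trees of infinite valence, of Le Boudec's groups with almost prescribed local action \cite{LB16}. The link between such groups and wreath products was found, in the locally finite case, by Le Boudec \cite{LB21}. Trees of infinite valence were used by Smith \cite{Smi} to construct non-discrete simple groups, whose quasi-isometric diversity was established by Giersbach \cite{Gie}. Part (b) is modelled on the embedding theorem of Genevois and Tessera for lamplighter groups \cite{GT}; we give a direct proof of the version we need. Theorem \ref{transfer} is proved in Section \ref{SecS}. In Sections \ref{SecMain} and \ref{SecApp} we apply it to families of perfect groups obtained by shearing a central extension, in the spirit of Gersten \cite{Ger}.

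The method has limits. Our simple groups contain non-abelian free subgroups, so we prove nothing about simple torsion groups, such as those in \cite{MOW}, or about simple amenable groups. We also do not know whether perfectness can be dropped in Corollary \ref{red}(b).

\section{Preliminaries}

A \emph{marked group} is a group $G$ together with a finite generating tuple $X$, which we usually omit from the notation. Two marked groups with $n$ generators are close if they satisfy the same relations of length at most $t$ for a large $t$. They form a compact open subspace of $\G$; see \cite[Section 2]{MOW} for details. Each isomorphism class in $\G$ is countable. Direct and free products are marked by the union of the generating tuples of the factors.

All graphs, including Cayley graphs, are undirected and unlabelled, without loops or multiple edges. We identify a connected graph with its vertex set, equipped with the path metric. A \emph{bi-Lipschitz equivalence} is a Lipschitz bijection with a Lipschitz inverse. Word length is denoted by $|\cdot|$, and $[g,h]=ghg^{-1}h^{-1}$. Throughout the paper, $C$ denotes the alternating group of degree $5$.

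We will use one quasi-isometry invariant. For a marked group $(G,X)$ and $t\in\N$, let $N_t$ be the normal closure, in the free group on $X$, of all words of length at most $t$ that represent $1$ in $G$. Put
\[
\Rel(G)=\{t\ge 1\mid N_t\ne N_{t-1}\}.
\]
Apart from the values $t\le 2$, this is the set of lengths of taut loops introduced in \cite{Bow}. It is called the \emph{relation range} in \cite{CL}.

\begin{lem}[Bowditch \cite{Bow}]\label{Bow}
If $G\qi H$, then there is $K\ge1$ such that $\Rel(H)$ meets $[t/K,Kt]$ for every $t\in\Rel(G)$ with $t\ge K$.
\end{lem}

The commutators of generators of $G$ with generators of $H$ have length $4$. Modulo these, a relation of length at most $t$ in $G\times H$ is the product of a relation of $G$ and a relation of $H$, each of length at most $t$. So for $t\ge4$, the group defined by the relations of $G\times H$ of length at most $t$ is the direct product of the corresponding groups for $G$ and $H$. It follows that
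\begin{equation}\label{prod}
\Rel(G\times H)\cap[5,\infty)=\big(\Rel(G)\cup\Rel(H)\big)\cap[5,\infty).
\end{equation}

Next, we recall a standard construction (cf.\ \cite{Cor}). Let $B$ be a marked group and let $P\subseteq B\setminus\{1\}$. We denote by $A(B,P)$ the quotient of $B\ast C$ by the relations
\[
[c,\,pc'p^{-1}]=1\qquad (c,c'\in C,\ p\in P).
\]
It is marked by the generators of $B$ and the non-trivial elements of $C$, and it is perfect whenever $B$ is.

Let $\Delta(P)$ be the graph with vertex set $B$ and edges $\{g,gp\}$, where $g\in B$ and $p\in P$. Then $A(B,P)=W\rtimes B$, where $W$ is the graph product of the groups $C_g=gCg^{-1}$ over $\Delta(P)$. For every $U\subseteq B$, killing the groups $C_g$ with $g\notin U$ retracts $W$ onto the graph product over the subgraph induced on $U$. In particular,
\begin{equation}\label{free}
\langle C,\,gCg^{-1}\rangle=C\ast gCg^{-1}\quad\mbox{ whenever } g\notin P\cup P^{-1}\cup\{1\}.
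\end{equation}

\begin{lem}\label{gw}
Let $B$ and $P$ be as above, and put $P_{\le t}=\{p\in P\mid |p|\le t\}$.
\begin{enumerate}
\item[(a)] Suppose that a bi-Lipschitz equivalence $\varphi\colon B\to B$ is also an isomorphism $\Delta(P)\to\Delta(P')$. Then $A(B,P)$ and $A(B,P')$ are bi-Lipschitz equivalent. If $\varphi$ is an automorphism of the Cayley graph of $B$, then their Cayley graphs are isomorphic.
\item[(b)] A word of length at most $t$ is trivial in $A(B,P)$ if and only if it is trivial in $A(B,P_{\le t})$.
\item[(c)] For every $p\in P$, there is $t\in\Rel(A(B,P))$ with $|p|\le t\le 8|p|$.
\item[(d)] If $B$ is finitely presented, then for every sufficiently large $t\in\Rel(A(B,P))$ there is $p\in P$ with $|p|\le t\le 8|p|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $\varphi$ induces an isomorphism $\varphi_*$ of the graph products. Consider the bijection $wg\mapsto\varphi_*(w)\varphi(g)$, where $w\in W$ and $g\in B$. It commutes with right multiplication by $C$, since $wgc=w(gcg^{-1})g$, and it acts as $\varphi$ on each coset $wB$. Both claims follow.

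(b) Suppose that the word is trivial in $A(B,P)$, and let $U$ be the set of images in $B$ of its prefixes. In $B\ast C$, the word equals a product of elements of the groups $C_g$ with $g\in U$. Applying the retraction, we see that this product is trivial in the graph product over $U$. The diameter of $U$ is at most $t$, so every edge of $\Delta(P)$ inside $U$ is an edge of $\Delta(P_{\le t})$. Hence the word is trivial in $A(B,P_{\le t})$. The converse is clear.

(c) For $c\ne 1$, the relation $[c,pcp^{-1}]$ has length at most $4|p|+4\le 8|p|$. By \eqref{free} it fails in $A(B,P_{\le |p|-1})$, so by (b) it does not belong to $N_{|p|-1}$.

(d) Suppose that $t$ exceeds the lengths of the relators in fixed finite presentations of $B$ and $C$, and that $8|p|<t$ for all $p\in P_{\le t}$. Then all defining relators of $A(B,P_{\le t})$ lie in $N_{t-1}$. By (b), $N_t=N_{t-1}$.
\end{proof}

\section{Simple groups with the geometry of a lamplighter}\label{SecS}

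In this section we prove Theorem \ref{transfer}. Let $A_0,A_1$ be infinite perfect marked groups. Put $F_i=A_i^5$, and let $X_i$ be the set of generators of $F_i$ together with their inverses. The group $C$ acts faithfully on $F_i$ by permuting the factors, and this action preserves $X_i$.

Let $Y=F_0\ast F_1$, with word metric $\d_Y$, and let $T$ be its Bass--Serre tree. The edges of $T$ are the elements of $Y$. The vertex set is $V=Y/F_0\sqcup Y/F_1$, and the edge $y$ joins $yF_0$ to $yF_1$. We say that $yF_i$ has \emph{type} $i$, and we write $v_i$ for the vertex $F_i$.

\begin{defn}
A type-preserving automorphism $g$ of $T$ is \emph{affine} if for every vertex $v$, say of type $i$, there is $\sigma(g,v)\in C$ such that
\[
g(yf)=g(y)\cdot\sigma(g,v)(f)\qquad\mbox{for all } y\in v,\ f\in F_i .
\]
We let $S=S(A_0,A_1)$ be the set of affine automorphisms $g$ such that $\sigma(g,v)=1$ for all but finitely many $v$.
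\end{defn}

We have $\sigma(gh,v)=\sigma(g,hv)\sigma(h,v)$ and $\sigma(g^{-1},gv)=\sigma(g,v)^{-1}$, so $S$ is a group. Let $C^{(V)}$ be the set of finitely supported functions $V\to C$. For $g\in S$, define $\lambda_g\in C^{(V)}$ by $\lambda_g(v)=\sigma(g,g^{-1}v)$. Then
\begin{equation}\label{coc}
\lambda_{gh}(v)=\lambda_g(v)\,\lambda_h(g^{-1}v).
\end{equation}

\begin{lem}\label{coord}
The map $g\mapsto(\lambda_g,g(1))$ is a bijection $S\to C^{(V)}\times Y$.
\end{lem}

\begin{proof}
Given $(\lambda,y_0)$, we construct its preimage $g$ by induction on the distance from the edge $1$, starting with $g(1)=y_0$. Suppose that $g$ has been defined on an edge $y$, but not yet on the other edges at its endpoint $v=yF_i$. We must have $gv=g(y)F_i$ and
\[
g(yf)=g(y)\cdot\lambda(gv)(f)\qquad\mbox{for all } f\in F_i.
\]
This formula maps the edges at $v$ bijectively onto the edges at $gv$. Since $\lambda(gv)$ is an automorphism of $F_i$, the formula remains valid when $y$ is replaced by any edge at $v$. The resulting map is a covering $T\to T$, hence an automorphism. It belongs to $S$, and every step of the construction was forced.
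\end{proof}

The group $Y$ acts on $T$ by left multiplication and forms the subgroup $\{g\mid\lambda_g\equiv1\}$ of $S$. For $c\in C$ and $i\in\{0,1\}$, let $c^{(i)}\in S$ be the element that fixes the edge $1$ and whose function $\lambda$ equals $c$ at $v_i$ and $1$ elsewhere. By \eqref{coc}, these elements form a subgroup $C^{(i)}\cong C$. The construction above shows that $C^{(i)}$ fixes pointwise the half-tree on the $v_{1-i}$ side of the edge $1$. Comparing coordinates, we also obtain
\begin{equation}\label{conj}
c^{(i)}f=c(f)\,c^{(i)}\qquad\mbox{for all } c\in C,\ f\in F_i.
\end{equation}

\begin{defn}
The \emph{lamplighter graph} $L=L(F_0,F_1)$ has vertex set $C^{(V)}\times Y$ and edges of two kinds:
\begin{enumerate}
\item[(i)] $(\lambda,y)$ is adjacent to $(\lambda,y')$ if $\d_Y(y,y')=1$;
\item[(ii)] $(\lambda,y)$ is adjacent to $(\lambda',y)$ if $\lambda$ and $\lambda'$ differ at exactly one vertex, and this vertex is an endpoint of $y$.
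\end{enumerate}
We call $y$ the \emph{cursor} of $(\lambda,y)$.
\end{defn}

\begin{lem}\label{cay}
The group $S$ is generated by $X_0\cup X_1\cup C^{(0)}\cup C^{(1)}$, and the corresponding Cayley graph is isomorphic to $L$.
\end{lem}

\begin{proof}
Let $g$ have coordinates $(\lambda,y)$. By \eqref{coc}, for $x\in X_i$ the element $gx$ has coordinates
\[
\big(\lambda,\ y\cdot\lambda(yF_i)(x)\big).
\]
As $x$ runs over $X_i$, so does $\lambda(yF_i)(x)$. This gives the edges of the first kind. The coordinates of $gc^{(i)}$ are obtained from $(\lambda,y)$ by multiplying $\lambda(yF_i)$ on the right by $c$. This gives the edges of the second kind. Since $L$ is connected, the given set generates $S$.
\end{proof}

We mark $S$ by the generators of $F_0$ and $F_1$ and the non-trivial elements of $C^{(0)}$ and $C^{(1)}$. The next proof is the classical double commutator argument (cf.\ \cite{Tit,LB16}).

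\begin{lem}\label{simple}
The group $S$ is simple.
\end{lem}

\begin{proof}
Let $N\lhd S$, let $1\ne g\in N$, and fix $i\in\{0,1\}$. All vertices of $T$ have degree at least $3$, so $S$ acts faithfully on the space of ends of $T$. Choose a ray whose end is moved by $g$. If $y$ is a sufficiently distant edge of this ray, then the set $U$ of ends lying beyond $y$ satisfies $gU\cap U=\emptyset$. Types alternate along the ray, so we may assume that the far endpoint of $y$ has type $i$. Then $yC^{(i)}y^{-1}$ is supported in $U$.

For $h,k\in yC^{(i)}y^{-1}$, the element $ghg^{-1}$ is supported in $gU$ and so commutes with $h$ and $k$. Hence $[h^{-1},k]=[[g,h],k]\in N$. Since $C$ is perfect, $N$ contains $C^{(i)}$.

By \eqref{conj}, $N$ contains $c(f)f^{-1}$ for all $c\in C$ and $f\in F_i$. In particular, it contains $(a,a^{-1},1,1,1)$ for every $a\in A_i$. Taking the commutator with $(b,1,1,1,1)$, we get $([a,b],1,1,1,1)\in N$. As $A_i$ is perfect, $N$ contains the first factor of $F_i$, and therefore all of $F_i$. This holds for $i=0,1$, so $N=S$ by Lemma \ref{cay}.
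\end{proof}

Our next goal is to recover $F_0$ and $F_1$ from the geometry of $L$. For $\lambda\in C^{(V)}$ and $v\in V$, the set
\[
\Lf(\lambda,v)=\{(\mu,y)\in L\mid y\in v,\ \mbox{ and } \mu=\lambda \mbox{ on } V\setminus\{v\}\}
\]
is called a \emph{leaf}. The cursor map $L\to Y$ is $1$-Lipschitz, and the distance between two points of a leaf exceeds the distance between their cursors by at most $1$. Since $F_i$ is isometrically embedded in $Y$, a leaf over a vertex of type $i$ is quasi-isometric to $F_i$.

Consecutive cursors along a path in $L$ have a common endpoint in $T$. This gives the following observation.
\begin{itemize}
\item[$(\ast)$] If the cursor of a path in $L$ never equals a given edge $e$ of $T$, then it stays in one component of $T\setminus e$, and the values of $\lambda$ on the other component do not change along the path.
\end{itemize}

\begin{lem}\label{div}
Let $\Lf$ and $\Lf'$ be distinct leaves. For every $r$, only finitely many points of $\Lf$ are within distance $r$ of $\Lf'$.
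\end{lem}

\begin{proof}
Let $\Lf=\Lf(\lambda,v)$ and $\Lf'=\Lf(\lambda',v')$. If $v\ne v'$, put $w=v'$. Otherwise choose $w\ne v$ with $\lambda(w)\ne\lambda'(w)$. Along any path from $\Lf$ to $\Lf'$, the cursor is incident to $w$ at some moment. By $(\ast)$, it must visit the first edge $e$ of the segment from $v$ to $w$. So the points in question have cursors within distance $r$ of $e$, and $\Lf$ has only finitely many such points.
\end{proof}

Let $\Pi$ be the Cayley graph of $\Z^2$ with respect to $(1,0)$, $(0,1)$, $(1,1)$. It is the $1$-skeleton of a triangulation of the plane.

\begin{lem}\label{plane}
For every $K\in\N$ there is a constant $K'$, depending only on $K$ and $L$, with the following property. If a map $\rho\colon\Pi\to L$ satisfies
\[
K^{-1}\d(p,q)-K\le\d(\rho(p),\rho(q))\le K\d(p,q)\qquad\mbox{for all } p,q\in\Pi,
\]
then $\rho(\Pi)$ lies in the $K'$-neighborhood of a leaf.
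\end{lem}

\begin{proof}
Write $\rho(p)=(\lambda_p,y_p)$. For an edge $e$ of $T$ and $r\ge0$, put
\[
Z(e,r)=\{p\in\Pi\mid\d_Y(y_p,e)\le r\}.
\]

\emph{Step 1. Each connected component of $Z(e,r)$ has at most $D(r)$ points, where $D(r)$ depends only on $r$, $K$ and $L$.} Let $m$ be the cardinality of the ball of radius $r+K$ about $e$ in $Y$. If $p,q\in Z(e,r)$ are adjacent, then $\rho(p)$ and $\rho(q)$ are joined by a path whose cursors lie in this ball. Hence $\lambda_p$ and $\lambda_q$ agree away from the endpoints of these $m$ edges. So the image of a component has at most $m|C|^{2m}$ points. The fibers of $\rho$ have diameter at most $K^2$, and the claim follows.

Put $M=K(2D(K)+1)$, and say that $p$ is \emph{far from $e$} if $\d_Y(y_p,e)>M$. By Step 1, every point of $\Pi$ is within distance $D(M)$ of a point that is far from $e$.

\smallskip
\emph{Step 2. If $p$ and $q$ are far from $e$, then $y_p$ and $y_q$ lie in the same component of $T\setminus e$, and $\lambda_p=\lambda_q$ on the other component.} Let $Z=Z(e,K)$. A path from $p$ to $q$ in $\Pi\setminus Z$ gives a path from $\rho(p)$ to $\rho(q)$ in $L$ whose cursor avoids $e$. By $(\ast)$, it is enough to find such a path.

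Suppose there is none. Let $O$ be the component of $\Pi\setminus Z$ containing $p$, and let $\omega$ be the set of edges of $\Pi$ with exactly one end in $O$. Then $\omega$ is the disjoint union of the sets $\omega_{Z'}$, where $Z'$ runs over the components of $Z$ and $\omega_{Z'}$ consists of the edges joining $O$ to $Z'$. A triangle of $\Pi$ contains an even number of edges of $\omega$ and meets at most one component of $Z$. Hence it contains an even number of edges of each $\omega_{Z'}$. As the plane is simply connected, the parity of the number of times a path crosses $\omega_{Z'}$ depends only on the endpoints of the path.

A path from $p$ to $q$ crosses $\omega$ an odd number of times, so this parity is odd for some $Z'$. Thus every path from $p$ to $q$ meets $Z'$. On the other hand, both $p$ and $q$ are at distance greater than $2D(K)$ from $Z$ by the choice of $M$. So they lie outside the smallest coordinate rectangle containing $Z'$, and they can be joined by a path going around this rectangle. This is a contradiction.

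\smallskip
\emph{Step 3. Construction of the leaf.} Orient each edge $e$ of $T$ toward the component of $T\setminus e$ that contains the cursors of the points far from $e$. There is no infinite directed path $e_1,e_2,\ldots$. Indeed, for a fixed $p$ and large $n$, the point $p$ would be far from $e_n$, while $e_n$ would point away from $y_p$. Hence there is a vertex $v$ all of whose edges point toward $v$.

For an edge $e$ at $v$, let $T_e$ be the component of $T\setminus e$ not containing $v$. Define $\lambda\colon V\to C$ by setting $\lambda(v)=1$ and $\lambda=\lambda_q$ on $T_e$, where $q$ is any point far from $e$. This is well defined by Step 2. A fixed point of $\Pi$ is far from all but finitely many edges, so $\lambda$ has finite support.

Let $p\in\Pi$. Either $y_p\in v$, or $y_p$ lies in some $T_e$, in which case $p$ is not far from $e$. In both cases $y_p$ is within distance $M$ of the coset $v$. Further, for each edge $e$ at $v$ we can choose $q$ far from $e$ with $\d(p,q)\le D(M)$. Then $\lambda=\lambda_q$ on $T_e$, and $\d(\rho(p),\rho(q))\le KD(M)$. It follows that, on $V\setminus\{v\}$, the functions $\lambda_p$ and $\lambda$ differ only at endpoints of edges in the ball of radius $KD(M)$ about $y_p$. We can move the cursor through this ball, correct these values, and then move it to the coset $v$. This joins $\rho(p)$ to $\Lf(\lambda,v)$ by a path whose length is bounded in terms of $K$ and $L$.
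\end{proof}

\begin{lem}\label{leaf}
Let $G_1$ and $G_2$ be infinite finitely generated groups. The image of every quasi-isometric embedding $G_1\times G_2\to L$ lies in a bounded neighborhood of a leaf.
\end{lem}

\begin{proof}
Every element of $G_1$ or $G_2$ lies on a bi-infinite geodesic. So $G_1\times G_2$ is covered by the planes $\alpha\times\beta$, where $\alpha$ and $\beta$ are such geodesics. By Lemma \ref{plane}, each plane is mapped into the $K'$-neighborhood of a leaf $\Lf_{\alpha,\beta}$, where $K'$ does not depend on the plane. The lines $\alpha\times\{\beta(0)\}$ and $\alpha\times\{\beta'(0)\}$ are at finite Hausdorff distance, so Lemma \ref{div} gives $\Lf_{\alpha,\beta}=\Lf_{\alpha,\beta'}$. Similarly, $\Lf_{\alpha,\beta'}=\Lf_{\alpha',\beta'}$. Thus all these leaves coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
The group $S$ is finitely generated and simple by Lemmas \ref{cay} and \ref{simple}. The cursor map is $1$-Lipschitz and restricts to the identity on $Y\le S$, so the subgroups $A_i\le F_i\le Y$ are undistorted.

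The rules in the proof of Lemma \ref{cay} compute the coordinates of a word of length $t$ in the generators of $S$. The computation only compares elements of $Y$ of length at most $t$, and their cosets. By the normal form theorem for free products, the outcome is determined by the relations of $A_0$ and $A_1$ of length at most $2t$. This proves continuity.

(a) We use primes for the objects associated with $A_0',A_1'$. Let $\psi_i\colon F_i\to F_i'$ be bi-Lipschitz equivalences. After composing with translations, we may assume that $\psi_i(1)=1$. Applying $\psi_0$ and $\psi_1$ to the syllables of normal forms gives a bijection $\Psi\colon Y\to Y'$. If the normal form of $y$ does not end in $F_i$, then
\[
\Psi(yf)=\Psi(y)\psi_i(f)\qquad\mbox{for all } f\in F_i.
\]
Therefore $\Psi$ is a bi-Lipschitz equivalence and induces an isomorphism $T\to T'$. The bijection $(\lambda,y)\mapsto(\lambda\circ\Psi^{-1},\Psi(y))$ from $L$ to $L'$ preserves the edges of the second kind and acts as $\Psi$ on each set $\{\lambda\}\times Y$. So it is a bi-Lipschitz equivalence. It is a graph isomorphism if both $\psi_i$ are. It remains to apply Lemma \ref{cay}.

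(b) Let $\Phi\colon L\to L'$ be a quasi-isometry with coarse inverse $\Phi'$, and let $\Lf$ be a leaf of $L$. Every leaf is quasi-isometric to a product of two infinite groups. By Lemma \ref{leaf}, $\Phi(\Lf)$ lies in a bounded neighborhood of a leaf $\Lf'$ of $L'$, and $\Phi'(\Lf')$ lies in a bounded neighborhood of a leaf $\Lf''$ of $L$. Then $\Lf$ lies in a bounded neighborhood of $\Lf''$, so $\Lf''=\Lf$ by Lemma \ref{div}. Hence $\Phi$ and $\Phi'$ induce coarsely inverse quasi-isometries between $\Lf$ and $\Lf'$.
\end{proof}

\section{Proof of the main theorem}\label{SecMain}

We will apply Theorem \ref{transfer} to groups of the form $A(B,P)$. For this we need a perfect group $B$ with bi-Lipschitz self-maps that change the lengths of infinitely many elements of $P$ independently of each other.

Let $\FF$ be the free group on $a,b$. We choose words $s_1,s_2,s_3,r_1,r_2,\ldots$, each of the form
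\[
a^{m_1}b^{\e_1}\cdots a^{m_q}b^{\e_q},\qquad q\ge100,\quad \e_j=\pm1,\quad m\le|m_j|\le 2m,
\]
where $q$ and $m\ge1$ depend on the word. We require that no absolute value $|m_j|$ occurs twice in the whole family, and that:
\begin{enumerate}
\item[(i)] the exponent sums of $a$ and $b$ in $s_1$ are $1$ and $0$, and the exponent sum of $b$ in $s_2$ is $1$;
\item[(ii)] the lengths $\ell_i=|r_i|$ satisfy $\ell_{i+1}\ge(i+1)^2\ell_i$.
\end{enumerate}
For $s_1$, one can take the absolute values $201,\ldots,299,301$ with the signs $+,-,-,+$ repeated, and alternating $\e_j$. For $s_2$, take $q=101$ and alternating $\e_j$ starting with $1$. The other words are chosen one at a time with large $m$.

A subword $b^{\pm1}a^kb^{\pm1}$ determines the cyclic word in which it occurs, its position and its orientation. So a piece contains at most one letter $b^{\pm1}$, and it has length at most $4m+1$ in a word of length at least $100m$. Thus the family satisfies $C'(1/12)$ and contains no proper powers. Let $R$ be the normal closure of the whole family in $\FF$, and let $R_0$ be the normal closure of $s_1,s_2,s_3$.

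\begin{lem}\label{nu}
For each word $r$ of the family there is a homomorphism $\nu_r\colon R\to\Z$, invariant under conjugation by $\FF$, that sends $r$ to $1$ and the other words of the family to $0$. Moreover,
\begin{equation}\label{iso}
\sum_r|\nu_r(w)|\,|r|\le 2|w|\qquad\mbox{for all } w\in R.
\end{equation}
\end{lem}

\begin{proof}
The $2$-complex of a $C'(1/6)$ presentation without proper powers is aspherical, so $R/[R,R]$ is a free $\Z[\FF/R]$-module on the relators (see \cite{CCH}). Hence $R/[\FF,R]$ is free abelian on the relators. We let the $\nu_r$ be its coordinate functions.

We prove \eqref{iso} by induction on $|w|$. By Greendlinger's lemma \cite[Section V.4]{LS}, a non-trivial reduced word $w\in R$ contains a subword $u$ such that $uu'$ is a cyclic permutation of some $r^{\pm1}$ and $|u|>\frac34|r|$. Replacing $u$ by $(u')^{-1}$ shortens $w$ by at least $|r|/2$. It changes $\nu_r$ by $\pm1$ and leaves the other coordinates unchanged.
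\end{proof}

From now on, let
\[
B=\langle a,b,z\mid [a,z]=[b,z]=s_1=s_2=1,\ s_3=z\rangle .
\]
This group is perfect by (i). It is the quotient of $\FF\times\langle z\rangle$ by the subgroup
\begin{equation}\label{ker}
\{wz^{-\nu_{s_3}(w)}\mid w\in R_0\}.
\end{equation}
In particular, $z$ has infinite order in $B$, and $B/\langle z\rangle=\FF/R_0$. Each $\nu_{r_i}$ vanishes on $R_0$, so the elements $r_i^{\pm1}$, $i\ge1$, have non-trivial and pairwise distinct images in $B/\langle z\rangle$.

\begin{lem}\label{shear}
\begin{enumerate}
\item[(a)] For all $i\ge1$ and $k\in\Z$, the length of $r_iz^k$ in $B$ lies between $\frac12(\ell_i+|k|)$ and $\ell_i+|k|$.
\item[(b)] Let $D\in\N$, and let $d_i$ be integers with $|d_i|\le D\ell_i$. Then there is a bi-Lipschitz equivalence $\varphi\colon B\to B$ that preserves each coset of $\langle z\rangle$ and satisfies
\[
\varphi(gz)=\varphi(g)z,\qquad \varphi(gr_i)=\varphi(g)\,r_iz^{d_i}\qquad\mbox{for all } g\in B,\ i\ge1.
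\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The upper bound is clear. Suppose that $r_iz^k=wz^n$ in $B$, where $w\in\FF$. By \eqref{ker}, we have $w\in R_0r_i$, $\nu_{r_i}(w)=1$ and $\nu_{s_3}(w)=k-n$. Now \eqref{iso} gives $\ell_i+|k-n|\le2|w|$, whence $\ell_i+|k|\le 2(|w|+|n|)$.

(b) Put $\theta=\sum_id_i\nu_{r_i}$. This is a conjugation invariant homomorphism $R\to\Z$ that vanishes on $R_0$, and $|\theta(w)|\le2D|w|$ by \eqref{iso}. For $g\in\FF$, let
\[
f(g)=\min_{w\in R}\big(\theta(w)+2D|w^{-1}g|\big).
\]
The minimum exists because all terms are integers not less than $-2D|g|$. The function $f$ is $2D$-Lipschitz, and $f(wg)=\theta(w)+f(g)$ for all $w\in R$. So $f$ descends to $\FF/R_0$, and we regard it as a Lipschitz function on $B$ that is constant on cosets of $\langle z\rangle$. Also,
\[
f(gr_i)=\theta(gr_ig^{-1})+f(g)=d_i+f(g).
\]
The map $\varphi(g)=gz^{f(g)}$ therefore satisfies the required identities. Its inverse is $g\mapsto gz^{-f(g)}$, and both maps are Lipschitz because $z$ is central.
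\end{proof}

These shears change the parameters additively, whereas the relation range only detects ratios. The following coding converts differences into ratios. List the pairs $(n,j)$ with $n\ge1$ and $0\le j\le n$ in lexicographic order as $(n_1,j_1),(n_2,j_2),\ldots$, so that $n_i\le i$. For $x\in\K$, put
\[
u_i(x)=|x_{n_i}-j_i|,\qquad p_i(x)=r_iz^{u_i(x)\ell_i},\qquad P_x=\{p_i(x)\mid i\ge1\},
\]
and let $A_x=A(B,P_x)$. This is an infinite perfect group. We have $0\le u_i(x)\le i$, and Lemma \ref{shear}(a) gives
\begin{equation}\label{len}
\tfrac12\,(1+u_i(x))\,\ell_i\ \le\ |p_i(x)|\ \le\ (1+u_i(x))\,\ell_i .
\end{equation}

\begin{lem}\label{family}
The map $x\mapsto A_x$ is continuous and injective. If $x\,E_{K_\sigma}\,y$, then $A_x$ and $A_y$ are bi-Lipschitz equivalent. Otherwise, $A_x^5$ and $A_y^5$ are not quasi-isometric.
\end{lem}

\begin{proof}
By \eqref{len}, the set $(P_x)_{\le t}$ depends on finitely many coordinates of $x$. So continuity follows from Lemma \ref{gw}(b). If $x_n\ne y_n$, take $i$ with $(n_i,j_i)=(n,x_n)$. Then $r_i$ belongs to $P_x$ but not to $P_y\cup P_y^{-1}\cup\{1\}$. By \eqref{free}, the marked groups $A_x$ and $A_y$ are distinct.

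Suppose that $|x_n-y_n|\le D$ for all $n$. Then $|u_i(x)-u_i(y)|\le D$ for all $i$, and we can apply Lemma \ref{shear}(b) with $d_i=(u_i(y)-u_i(x))\ell_i$. The resulting map satisfies $\varphi(gp_i(x))=\varphi(g)p_i(y)$ for all $g$ and $i$, so it is an isomorphism $\Delta(P_x)\to\Delta(P_y)$. By Lemma \ref{gw}(a), $A_x$ and $A_y$ are bi-Lipschitz equivalent.

Now suppose that $|x_n-y_n|$ is unbounded. Using pairs of the form $(n,x_n)$, we find an infinite set $I$ of indices such that $u_i(x)=0$ for $i\in I$, while $u_i(y)\to\infty$ along $I$. Assume that $A_x^5\qi A_y^5$. We apply Lemma \ref{gw}(c) to $A_y$, then \eqref{prod} and Lemma \ref{Bow}, and then Lemma \ref{gw}(d) to $A_x$. This gives a constant $K$ such that for every large $i\in I$ there is $k$ with
\begin{equation}\label{ratio}
K^{-1}\le\frac{|p_k(x)|}{|p_i(y)|}\le K .
\end{equation}
If $k\le i$, then $|p_k(x)|\le\ell_i$. For $k=i$ this holds because $u_i(x)=0$, and for $k<i$ because $(1+k)\ell_k\le\ell_{k+1}$. By \eqref{len}, the ratio is then at most $2/(1+u_i(y))$. If $k>i$, then
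\[
|p_k(x)|\ge\tfrac12\ell_{i+1}\ge\tfrac12(i+1)^2\ell_i\ge\tfrac12(i+1)\,|p_i(y)|.
\]
Both cases contradict \eqref{ratio} for large $i\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $S_x=S(A_x,A_x)$. By Theorem \ref{transfer} and Lemma \ref{family}, these groups are simple, they depend continuously on $x$, and $S_x\qi S_y$ if and only if $x\,E_{K_\sigma}\,y$. A fixed subtuple of the generators of $S_x$ generates the marked group $A_x$, so the map $x\mapsto S_x$ is injective. Since $\K$ is compact, it is an embedding.

Conversely, $\qi$ is a $K_\sigma$ relation on $\G$ by \cite{Tho}. By Rosendal's theorem \cite{Ros}, there is a Borel map $\xi\colon\G\to\K$ such that
\begin{equation}\label{xi}
G\qi H\quad\Longleftrightarrow\quad\xi(G)\,E_{K_\sigma}\,\xi(H).
\end{equation}
Its restriction to simple groups is a reduction in the opposite direction.
\end{proof}

\section{Simple overgroups and common Cayley graphs}\label{SecApp}

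We keep the notation of Section \ref{SecMain}.

\begin{proof}[Proof of Corollary \ref{red}]
For (a), take $\Sigma(G)=S_{\xi(G)}$, where $\xi$ is the map in \eqref{xi}.

For (b), consider the auxiliary group $\Gamma=A(B,\,B\setminus\{1,z,z^{-1}\})$. It is perfect, and it is non-amenable because it contains $C\ast C$ by \eqref{free}. For a perfect marked group $G$, put
\[
\Sigma(G)=S(A_{\xi(G)},\ G\times\Gamma).
\]
This defines a Borel map, and $\Sigma(G)$ is a simple group containing $G$ as an undistorted subgroup.

Suppose that $G\qi H$. Then $A_{\xi(G)}$ and $A_{\xi(H)}$ are bi-Lipschitz equivalent by Lemma \ref{family}. So are $G\times\Gamma$ and $H\times\Gamma$, by Whyte's theorem \cite{Why}. Theorem \ref{transfer}(a) gives $\Sigma(G)\qi\Sigma(H)$.

Conversely, suppose that $\Sigma(G)\qi\Sigma(H)$. By Theorem \ref{transfer}(b), $A_{\xi(G)}^5$ is quasi-isometric to $A_{\xi(H)}^5$ or to $(H\times\Gamma)^5$. We rule out the second possibility. By Lemma \ref{gw}(c) and \eqref{prod}, the set $\Rel((H\times\Gamma)^5)$ meets $[t,8t]$ for every large integer $t$. By Lemma \ref{gw}(d), \eqref{prod} and \eqref{len}, the set $\Rel(A_{\xi(G)}^5)$ misses the interval
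\[
\big(\,8(i+1)\ell_i,\ \tfrac12(i+1)^2\ell_i\,\big)
\]
for every large $i$. The ratio of the endpoints tends to infinity, so Lemma \ref{Bow} shows that these two groups are not quasi-isometric. Hence $A_{\xi(G)}^5\qi A_{\xi(H)}^5$. By Lemma \ref{family} and \eqref{xi}, we get $G\qi H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{same}]
Let $\overline B=B/\langle z^2\rangle$, marked by $(a,b,z,az,bz)$. This group is infinite and perfect, and $z$ has order $2$ in it. Two distinct vertices of its Cayley graph are adjacent exactly when their images in $B/\langle z\rangle$ are equal or adjacent. Therefore every permutation of $\overline B$ that preserves each coset of $\langle z\rangle$ is an automorphism of this graph.

For $\e\in\{0,1\}^\N$, let
\[
\overline P_\e=\{r_iz^{\e_i}\mid i\ge1\},\qquad \overline A_\e=A(\overline B,\overline P_\e).
\]
Apply Lemma \ref{shear}(b) with $d_i=\e_i$. The map $\varphi$ descends to a permutation of $\overline B$ that preserves each coset of $\langle z\rangle$ and sends $\Delta(\overline P_0)$ to $\Delta(\overline P_\e)$, where $0$ denotes the zero sequence. By Lemma \ref{gw}(a), all the groups $\overline A_\e$ have isomorphic Cayley graphs, and hence so do their fifth powers. By Theorem \ref{transfer}(a), the same is true of the simple groups $S(\overline A_\e,\overline A_\e)$.

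Recall that the elements $r_i^{\pm1}$ have non-trivial and pairwise distinct images in $B/\langle z\rangle$. So their lengths tend to infinity, and $\e\mapsto\overline A_\e$ is continuous by Lemma \ref{gw}(b). Moreover, by \eqref{free}, the subgroups $C$ and $r_iCr_i^{-1}$ commute in $\overline A_\e$ if and only if $\e_i=0$. Thus $\e\mapsto S(\overline A_\e,\overline A_\e)$ is a continuous injection of the Cantor set into $\G$. Since isomorphism classes in $\G$ are countable, its image contains $2^{\aleph_0}$ pairwise non-isomorphic groups.
\end{proof}

\end{document}
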